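\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\VV}{\mathbb V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sN}{\mathscr N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hG}{\widehat G}
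\newcommand{\hM}{\widehat M}
\newcommand{\hT}{\widehat T}
\newcommand{\hR}{\widehat R}
\newcommand{\bR}{\overline R}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Stop}{\Sigma^{\mathrm{top}}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Arithmetic level raising on the basic locus of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a higher Abel--Jacobi map to the irreducible components of the basic locus of a proper Shimura variety of Hodge type, whatever the dimension of that locus. Under residual hypotheses of the usual kind, we prove that it is surjective at general level raising primes, and we give a criterion for it to be bijective modulo the maximal ideal. When the basic locus lies just below the middle dimension, we deduce that the classical $\ell$-adic Abel--Jacobi map is surjective. The proof is uniform in the group.
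\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cycles on the basic locus}\label{ss:intro}
Let $(\mathbf G,\mathbf X)$ be a Shimura datum of Hodge type with reflex field $E$, whose Shimura varieties are proper of dimension $n$. Let $p>2$ be a prime, $v\mid p$ a place of $E$, and $K=K_pK^p$ a neat level with $K_p$ hyperspecial. Let $Y$ be the geometric special fiber at $v$ of the canonical integral model \cite{Kis}. Put $G=\mathbf G_{\Q_p}$, let $b$ represent the basic element of $B(G,\mu)$, and let
$$d=\operatorname{rank}_{\Q_p}G-\operatorname{rank}_{\Q_p}J_b$$
be its defect. The basic locus $Y_\bas\subset Y$ has pure codimension $c=(n+d)/2$.

By work of Nie \cite{Nie}, Zhou--Zhu \cite{ZZ} and He--Zhou--Zhu \cite{HZZ}, the irreducible components of $Y_\bas$ are indexed by
$$\coprod_{a=1}^{\sN}\mathbf I(\Q)\backslash\mathbf I(\mathbb A_f)/\cJ_aK^p .$$
Here $\mathbf I$ is a definite inner form of $\mathbf G$, the $\cJ_a$ are very special parahoric subgroups of $\mathbf I(\Q_p)$, and $\sN$ is a weight multiplicity of the representation $V=V_\mu$ of $\hG$. Let $k=\overline{\F}_\ell$, and let $\cZ$ be the $k$-vector space with these components as a basis. It is a sum of $\sN$ spaces of algebraic modular forms. For arithmetic applications one needs answers to two further questions.
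\begin{enumerate}
\item[(i)] Which part of the cohomology of $Y$ is produced by the cycles in $\cZ$?
\item[(ii)] What relations do their classes satisfy?
\end{enumerate}

For $d=0$, Xiao--Zhu \cite{XZ} answered both questions with $\overline\Q_\ell$-coefficients at general Satake parameters. For $d>0$ the cycle classes lie outside the middle degree, so they vanish on the generic part of the cohomology.

For $d=1$ one can use the Abel--Jacobi map instead. Its surjectivity at level raising primes is called \emph{arithmetic level raising}. Statements of this kind drive the bounds on Selmer groups in \cite{BD,LT,LTXZZ}. It was proved for curves by Ribet \cite{Rib89}, for Hilbert and quaternionic varieties by Liu--Tian \cite{LT}, and for $\mathrm U(2r-1,1)$ by Liu--Tian--Xiao \cite{LTX}; see also \cite{Wang}. These proofs use explicit descriptions of the components, which exist only for a few groups. For $d\geq2$ the Abel--Jacobi map also vanishes on the generic part, and we know of no earlier general statement.

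We treat all groups and all $d$ together. Let $R$ be the spherical Hecke algebra of $G(\Q_p)$ over $k$, and let $R_b$ be the center of the Iwahori--Hecke algebra of $J_b(\Q_p)$. The transfer map $\Spec R_b\to\Spec R$ is finite, with image of codimension $d$. Fix a closed point $y$ of $\Spec R_b$. Its image is a Satake parameter $s\in\hG\sigma$, which we call a \emph{level raising parameter}. Let $\fa$ be the kernel of the map of completed local rings $\hR_s\to\widehat{R}_{b,y}$. For $\mathrm{GL}_2$ it is generated by $T_p^2-(p+1)^2S_p$.

Let $\fn$ be a maximal ideal of the prime-to-$p$ spherical Hecke algebra, and put $\fm=(\fn,s)$. Let $\Sh_\cI$ be the Shimura variety over $\overline E$ of level $\cI K^p$, with $\cI\subset K_p$ an Iwahori subgroup. Fix $q=p^f$ as in \S\ref{sss:f}; any sufficiently divisible $f$ will do, independently of $\ell$. Write $\Frob_q$ for the arithmetic Frobenius. We use two hypotheses.
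\begin{enumerate}
\item[(H1)] $H^j(\Sh_\cI,k)_\fn=0$ for $j\neq n$.
\item[(H2)] Every eigenvalue of $s^f$ on $V$ is an eigenvalue of $q^{n/2}\Frob_q$ on every irreducible $\mathrm{Gal}(\overline E/E)$-subquotient of $H^n(\Sh_\cI,k)_\fm$.
\end{enumerate}
By \cite[Theorem 1.5]{YZ}, (H1) holds if $\fn$ is generic at one auxiliary unramified odd prime. Hypothesis (H2) is a residual irreducibility condition. It holds if each subquotient is the Galois representation on $V$ predicted by $\fm$.

Put $H=H^n(Y,k(c))_\fm$, and let $H^\Tate$ be the generalized $1$-eigenspace of $\Frob_q$. Under (H1), the Gysin map is a morphism $\cZ_{\fn,y}\to H[d]$ in the derived category of $\hR_s$-modules. Its source is killed by $\fa$. For regular $s$ it therefore defines a \emph{higher Abel--Jacobi map}
$$\AJ:\cZ_{\fn,y}\longrightarrow\Ext^d_{\hR_s}(\hR_s/\fa,H)\cong H/\fa H .$$
For $d=0$ this is the cycle class map.

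\begin{thmA}[See Theorem \ref{thm:main}]
Let $\ell$ be good and let $s$ be a general level raising parameter. Assume \textup{(H1)} and \textup{(H2)}.
\begin{enumerate}
\item The image of $\AJ$ is $H^\Tate/\fa H^\Tate$.
\item Suppose also that $p$ is an eigenvalue of $\Ad(s)$ of multiplicity exactly $d$, and that $H^n(\Sh_\cI,k)/\fm$ is unramified at $v$. Then $\AJ$ induces an isomorphism
$$\cZ_{\fn,y}/\fm\xrightarrow{\ \sim\ }H^\Tate/\fm .$$
\end{enumerate}
\end{thmA}

Good primes are defined in \S\ref{sss:good}; the main requirement is that $\ell$ be banal at $p$. General parameters are defined in Definitions \ref{def:regular} and \ref{def:general}.

If $H\neq0$, part (1) shows that $\fn$ occurs in the algebraic modular forms on $\mathbf I$ of very special level at $p$, and it realizes this congruence by cycles. Part (2) is a Jacquet--Langlands correspondence modulo $\ell$ that preserves multiplicities. The theorem applies, for example, to compact forms of Siegel varieties of any genus $g$, where $d=\lceil g/2\rceil$; see \S\ref{ss:examples}.

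\subsection{Application to the classical Abel--Jacobi map}
Let $\cO=W(k)$, and let $\cZ_\cO$ be the free $\cO$-module on the components of $Y_\bas$.

\begin{thmB}[See \S\ref{ss:proofB}]
Keep the hypotheses of Theorem \textup{A(1)}. Suppose that $d=1$ and $\ell\nmid f$. Then the $\ell$-adic Abel--Jacobi map induces a surjection
$$\cZ_{\cO,\fn}\longrightarrow H^1\big(\F_q,H^{2c-1}(Y,\cO(c))_\fm\big).$$
\end{thmB}

This covers, for instance, unitary groups of signature $(a,a')$ at inert primes, for all odd $a$ and $a'$.

Our hypotheses differ from those of \cite{LT,LTX}, so we do not claim to contain their theorems word for word. The results of Zhou \cite{Zhou} and of \cite{Tao,Tao2} concern higher Chow cycles when $d=0$. They are of a different nature and are not recovered here.

\subsection{The proof of Theorem A}
We use X.~Zhu's unipotent categorical local Langlands correspondence \cite{Zhu25} and the local--global compatibility of Yang--Zhu \cite{YZ}. Both are cited from preprints. What we need is stated in \S\ref{sss:isoc} and in Theorems \ref{thm:zhu} and \ref{thm:global}. The correspondence attaches to the components of $X_\mu(b)$ a coherent complex on the stack of Langlands parameters. The proof then has two steps.
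\begin{enumerate}
\item Show that near a regular parameter each orbit of components gives a complex in nonpositive degrees whose $H^0$ has one generator, and that these generators map to a basis of a weight space of $V$.
\item Prove an Ihara lemma, which turns this into a surjection on cohomology.
\end{enumerate}

Step (1) is the main new point. We test the complex against the homology of $X_\nu(b)$ for \emph{all} cocharacters $\nu$, although only $\nu=\mu$ comes from our Shimura variety. The dimension formula puts the complex in nonpositive degrees. The Chen--Zhu formula and the theorem of \cite{HZZ} on stabilizers then count its generators. No geometric description of a component is needed.

For $\mathrm{GL}_n$, the local model of \S\ref{ss:regular} and the idea of deducing Ihara's lemma from exact sequences on it are due to X.~Yang \cite{Yang}. He also anticipates applications to arithmetic level raising for unitary groups. In step (2) we spread a vanishing statement from one Frobenius eigenvalue to all of them by irreducibility. This device goes back to Mazur's principle \cite{Rib90}.

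\subsection{Outline of the paper}
In \S\ref{s:adlv} we study the homology of affine Deligne--Lusztig varieties. In \S\ref{s:loc} we describe the stack of parameters near a regular point. Step (1) is carried out in \S\ref{s:local}. In \S\ref{s:global} we prove Ihara's lemma and Theorems A and B, and we give examples.

\section{Affine Deligne--Lusztig varieties}\label{s:adlv}

\subsection{Irreducible components}
\subsubsection{}\label{sss:good}
In \S\S\ref{s:adlv}--\ref{s:local}, $G$ is an unramified group over $\Q_p$ with no factor of type $E_7$ or $E_8$, and $b$ is basic of defect $d$. Put $J=J_b(\Q_p)$. Let $\hG\supset\hT$ be the pinned dual group over $k$, with Frobenius automorphism $\sigma$ and Weyl group $W$. Put $S=\hT^\sigma$.

An odd prime $\ell\neq p$ is \emph{good} if it exceeds the Coxeter numbers of the simple factors of $\hG$, does not divide the order of $\sigma$, and does not divide the pro-order of any compact subgroup of $G(\Q_p)$ or of $J$. We assume throughout that $\ell$ is good, and we fix $p^{1/2}\in k$.

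Let $M\subset G$ be the standard Levi subgroup of which the minimal Levi subgroup of $J_b$ is an inner form. The simple roots of $\hM$ form $d$ orbits under $\sigma$. Let $\lambda_b\in X^*(S)$ be the best integral approximation of the Newton point \cite{HV18,ZZ}. It lifts $\kappa(b)\in\pi_1(G)_\sigma$. If $d=1$, its projection to the rational span of the roots is, up to sign, half the restriction to $S$ of a simple root of $\hM$.

For dominant $\nu\in X^*(\hT)$, let $V_\nu$ and $\Delta_\nu$ be the dual Weyl module and the Weyl module. Their weight multiplicities are those of characteristic zero. For $\chi\in X^*(S)$, write $V_\nu(\chi)$ for the weight space.

\begin{theorem}\label{thm:known}
The variety $X_\nu(b)$ is nonempty if and only if $\nu$ lifts $\kappa(b)$. In that case the following hold.
\begin{enumerate}
\item \textup{(\cite{HV20}, \cite{HZZ})} It is locally of perfectly finite type. Its irreducible components are quasi-compact and form finitely many $J$-orbits.
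\item \textup{(\cite{Ham}, \cite{Zhu17})} $\dim X_\nu(b)=\langle\rho,\nu\rangle-d/2$.
\item \textup{(\cite{Nie}, \cite{ZZ})} The set $\Stop(X_\nu(b))$ of top-dimensional components has $\dim V_\nu(\lambda_b)$ orbits under $J$.
\item \textup{(\cite{HZZ})} The stabilizer of each element of $\Stop(X_\nu(b))$ is a very special parahoric subgroup of $J$.
\end{enumerate}
\end{theorem}

For every dominant $\nu$, put $\sN_\nu=\dim V_\nu(\lambda_b)$ and $\Pi_\nu=k[\Stop(X_\nu(b))]$. Then $\Pi_\nu$ is a sum of $\sN_\nu$ representations $\cInd_\cJ^Jk$ with $\cJ$ special.

\subsection{Hecke modules}
\subsubsection{}
Let $\cI_b\subset J$ be an Iwahori subgroup. Its Hecke algebra contains the Bernstein subalgebra $k[\Lambda]$, where $\Lambda=X^*(Z(\hM))^\sigma$. Its center $R_b$ is the ring of invariants of the relative Weyl group in $k[\Lambda]$; see \cite{Vig14}. The ring $k[\Lambda]$ is regular because $\ell$ is good. For a parahoric subgroup $\cJ$, the representation $\cInd_\cJ^Jk$ is a summand of $\cInd_{\cI_b}^Jk$, so $R_b$ acts on it.

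\begin{lemma}\label{lem:hecke}
Let $\cJ$ be a special parahoric subgroup and $Q=\cInd_\cJ^Jk$. For every finitely generated projective smooth representation $P$, the $R_b$-module $\Hom_J(Q,P)$ is maximal Cohen--Macaulay. For $P=\Pi_\nu$ it has rank $\sN_\nu$ at every generic point.
\end{lemma}

\begin{proof}
The module is a summand of $P^{\cI_b}$. By Jacquet's lemma \cite{Vig98}, $P^{\cI_b}$ is the space of invariants of the minimal Jacquet module of $P$ under the parahoric subgroup of the minimal Levi. The Jacquet functor preserves finitely generated projectives, since its right adjoint is exact and commutes with sums. Hence $P^{\cI_b}$ is finite projective over $k[\Lambda]$. This gives the first claim.

At a geometric generic point of $\Spec R_b$ the Iwahori--Hecke algebra is a matrix algebra. Its simple module comes from an unramified principal series, in which each special parahoric fixes exactly a line by the Iwasawa decomposition. Thus $\Hom_J(Q,\cInd_{\cJ'}^Jk)$ has rank one for every special $\cJ'$. Now apply Theorem \ref{thm:known}(3),(4).
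\end{proof}

\subsection{Homology}
\subsubsection{}\label{sss:isoc}
We use the sheaf theory of \cite{Zhu25} on the stack $\Isoc_G$ of $G$-isocrystals; see Theorems 1.1 and 1.2 there. The basic class defines a closed embedding $i$ of the classifying stack of $J$ into $\Isoc_G$. The functor $i_*$ from complexes of smooth $J$-representations is fully faithful, with right adjoint $i^!$.

For a representation $V'$ of $\hG$, take the $!$-pullback of its Satake sheaf to the stack of local shtukas of hyperspecial level. Let $\cT(V')$ be the direct image of this sheaf on $\Isoc_G$. The canonical duality on $\Isoc_G$ exchanges $\cT(V_\nu)$ and $\cT(\Delta_\nu)$. It fixes $i_*\cInd_\cJ^Jk$, and acts on Hecke operators by inversion.

The map from shtukas to $\Isoc_G$ is ind-proper, and its fibers are unions of affine Deligne--Lusztig varieties. So base change gives
$$C_\nu:=i^!\cT(V_\nu)=\varinjlim_Z R\Gamma_Z(X_{\leq\nu}(b),\mathcal K).$$
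Here $Z$ runs over the quasi-compact closed subsets, and $\mathcal K$ is the $!$-pullback of the Satake sheaf of $V_\nu$.

\begin{proposition}\label{prop:split}
We have $C_\nu\cong\Pi_\nu[-d]\oplus P^\bullet$, where $P^\bullet$ is a bounded complex of finitely generated projective representations in degrees $>d$. The first summand is embedded by fundamental classes.
\end{proposition}

\begin{proof}
Let $E_{\nu'}$ be the costalk of the Satake sheaf of $V_\nu$ at a point of the Schubert cell of type $\nu'\leq\nu$. This sheaf is the perverse $*$-extension from the open cell. Hence $E_\nu=k[-\langle2\rho,\nu\rangle]$, and for $\nu'<\nu$ the complex $E_{\nu'}$ lies in degrees $\geq\langle2\rho,\nu'\rangle+2$.

Let $Z\subset X_{\nu'}(b)$ be irreducible, locally closed and quasi-compact. The $!$-restriction $\mathcal K_Z$ is an iterated extension of the complexes $\omega_Z\otimes H^j(E_{\nu'})[-j]$. By Theorem \ref{thm:known}(2), $R\Gamma(Z,\mathcal K_Z)$ lies in degrees $\geq d$, and in degrees $\geq d+2$ if $\nu'<\nu$. Its $H^d$ is $k$ if $Z$ is dense in a top-dimensional component of $X_\nu(b)$, and is zero otherwise.

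Next we stratify. Let $X'\subset X_{\leq\nu}(b)$ be closed, nonempty and $J$-stable. Choose an irreducible component of $X'$, remove all other components, and intersect with the $X_{\nu'}(b)$ that contains the generic point. We obtain a subset $Z$ with compact open stabilizer $K_Z$, whose distinct translates are disjoint and open in $X'$. By Theorem \ref{thm:known}(1), $X_{\leq\nu}(b)$ is covered by the translates of one quasi-compact closed subset. Noetherian induction therefore gives a finite stratification by sets $J\cdot Z$.

It follows that $C_\nu$ is an iterated extension of the objects
$$\cInd_{K_Z}^JH^j(Z,\mathcal K_Z)[-j].$$
These representations are finitely generated, and they are projective because $\ell$ is good. So $C_\nu$ is represented by a bounded complex $P^d\to P^{d+1}\to\cdots$ of such representations, with $P^d=\Pi_\nu$.

The fundamental class of a top-dimensional component of $X_\nu(b)$ extends uniquely over the smaller $X_{\nu'}(b)$, since these contribute only in degrees $\geq d+2$. Hence $H^d(C_\nu)=P^d$, and the first differential is zero.
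\end{proof}

\section{Langlands parameters}\label{s:loc}

\subsection{The categorical correspondence}
\subsubsection{}
Let $\mathcal N\subset\hg$ be the nilpotent cone, and put
$$\Loc=\{(\phi,N)\in\hG\sigma\times\mathcal N\mid\Ad(\phi)N=pN\}/\hG .$$
Here $\phi$ is the image of an arithmetic Frobenius.

For good $\ell$ this is the stack of unipotent parameters of \cite{Zhu25}. Indeed, that stack is the completion of $\{(\phi,\tau)\mid\phi\tau\phi^{-1}=\tau^p\}/\hG$ along the locus where $\tau$ is unipotent. Since $\ell\nmid|G(\F_p)|$, the identity is an isolated reduced solution of $\sigma[\tau]=[\tau^p]$ in $\hT/\!/W$. So $\tau$ lies in the unipotent variety scheme-theoretically. As $\ell$ exceeds the Coxeter number, we can put $N=\log\tau$ \cite{Ser}.

Let $\cO_{\mathrm{ur}}$ be the structure sheaf of the locus $N=0$. The coherent Springer sheaf $\Spr$ is the direct image of the structure sheaf of the analogous derived stack for the Borel subgroup. A representation of $\hG$ defines a vector bundle on $\Loc$, denoted by the same letter.

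Put $R=k[\hG\sigma]^{\hG}$. The \emph{transfer homomorphism} $\theta:R\to R_b$ is induced by
$$\Spec k[\Lambda]=Z(\hM)_\sigma\longrightarrow\Spec R,\qquad t\longmapsto\rho_M(p)\,t\,\sigma .$$
Here $\rho_M(p)=(2\rho_M)(p^{1/2})$, and $2\rho_M$ is the sum of the positive coroots of $\hM$.

\begin{theorem}[X.~Zhu \cite{Zhu25}]\label{thm:zhu}
There is a fully faithful exact functor $\LL$ from finitely generated unipotent sheaves on $\Isoc_G$ to $D^b_{\mathrm{coh}}(\Loc)$ with the following properties.
\begin{enumerate}
\item $\LL\cT(V')\cong\cO_{\mathrm{ur}}\otimes V'$. If $\sigma^f=1$, the arithmetic $p^f$-Frobenius of $\cT(V')$, normalized to weight zero, corresponds to $\phi^f$.
\item $\LL$ sends $\cInd_\cI^{G(\Q_p)}k$, placed on the trivial isocrystal, to $\Spr$.
\item For basic $b$, the ring $R$ acts on $\LL(i_*\cInd_{\cI_b}^Jk)$ through $\theta$.
\end{enumerate}
\end{theorem}

Property (3) combines \cite{Zhu25} with the test function theorem. By construction, $R$ acts through the $S$-operators of central sheaves. On $\cInd_{\cI_b}^Jk$ such an operator is convolution with the trace of Frobenius on the central sheaf of $J_b$. By \cite{HR,AGLR}, this function is the transfer of the corresponding character.

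We compose $\LL$ with the Chevalley involution, if necessary, to match the convention for $X_\nu(b)$ in \cite{HZZ}. The Satake and Bernstein isomorphisms are normalized accordingly.

\subsection{Regular parameters}\label{ss:regular}
For $s\in\hT\sigma$, put $\hg_p=\ker(\Ad(s)-p)\subset\hg$. Choose a basis $e_1,\dots,e_r$ of $\hg_p$ consisting of $S$-eigenvectors. Denote the weight of $e_i$ by $-\beta_i$.

\begin{definition}\label{def:regular}
We call $s$ \emph{regular} if its centralizer in $\hG$ is $S$ and the differentials of $\beta_1,\dots,\beta_r$ are linearly independent.
\end{definition}

For $\mathrm{GL}_m$ and good $\ell$, this says that $s$ has distinct eigenvalues. From now on $s$ is regular, and $\hR$ is the completion of $R$ at $s$.

\begin{lemma}\label{lem:model}
The ring $\hR$ is the completed local ring of $S$ at $1$. Let $x\in S(\hR)$ be the universal point. Then the elements $u_i=\beta_i(x)-1$ are part of a regular system of parameters, and
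$$\Loc\otimes_R\hR\cong[\Spec B/S],\qquad B=\hR[N_1,\dots,N_r]/(u_1N_1,\dots,u_rN_r).$$
The universal parameter is $\phi=xs$, $N=\sum N_ie_i$.

For $A\subset\{1,\dots,r\}$ put $B_A=B/(N_i:i\in A)$. The pullback of $\Spr$ is a direct sum of modules $B_A$, and every $A$ occurs.
\end{lemma}

\begin{proof}
The stabilizer $S$ of $s$ is linearly reductive, and $Ss$ is a slice to the orbit of $s$. By the slice theorem \cite{AHR}, the base change of $\hG\sigma/\hG$ to $\hR$ is $[\Spec\hR/S]$, with trivial action and $\phi=xs$.

The operator $\Ad(xs)-p$ is invertible on every eigenspace of $\Ad(s)$ other than $\hg_p$. It multiplies $e_i$ by a unit times $u_i$. Since the $\beta_i$ are independent, some cocharacter of $S$ contracts $\hg_p$, so $\hg_p\subset\mathcal N$. This gives the presentation of $\Loc$.

The Borel subgroups fixed by $xs$ form a finite \'etale scheme. Its points are the $\sigma$-stable Borel subgroups containing $\hT$. One with nilradical $\mathfrak u$ contributes to $\Spr$ the Koszul complex of the $u_iN_i$ with $e_i\in\mathfrak u$, over the polynomial ring in these $N_i$. The sequence is regular, so the contribution is $B_A$ with $A=\{i\mid e_i\notin\mathfrak u\}$. Every $A$ occurs, because a generic cocharacter of $S$ can have any signs on the $\beta_i$.
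\end{proof}

\subsubsection{}
Coherent sheaves on $[\Spec B/S]$ are finitely generated $X^*(S)$-graded $B$-modules, with $\deg N_i=\beta_i$. Let $\mathsf D$ be their bounded derived category. Write $L(\chi)=L\otimes k_\chi$, so that $B(\chi)$ is generated in degree $\chi$.

The ring $B$ is a complete intersection of dimension $\dim\hR$. It has a unique maximal graded ideal, with residue field $k$. We regard $\hR$ as the quotient $B/(N_1,\dots,N_r)$; it is the pullback of $\cO_{\mathrm{ur}}$.

Let $B'$ be a quotient of $B$ by some of the $N_j$ and $u_j$ with $j\neq i$, at most one for each $j$. Then $B'$ is the quotient by $u_iN_i$ of a ring in which $u_i$ and $N_i$ are nonzerodivisors. So we have exact sequences
\begin{gather}
0\to B'/N_i\xrightarrow{\ u_i\ }B'\to B'/u_i\to0,\label{eq:ses1}\\
0\to(B'/u_i)(\beta_i)\xrightarrow{\ N_i\ }B'\to B'/N_i\to0.\label{eq:ses2}
\end{gather}

For $\mathcal F$ in the source of $\LL$, let $\mathcal F^\wedge\in\mathsf D$ be the pullback of $\LL\mathcal F$. Full faithfulness and flat base change give
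\begin{equation}\label{eq:bc}
\RHom(\mathcal F^\wedge,\mathcal G^\wedge)=\RHom(\mathcal F,\mathcal G)\otimes_R\hR .
\end{equation}

\subsection{Level raising parameters}
Suppose now that $s=\rho_M(p)t\sigma$ with $t\in Z(\hM)$, and let $y\in\Spec R_b$ be the image of $t$. For each $\sigma$-orbit of simple roots of $\hM$, the sum of the pinning vectors lies in $\hg_p$. We take these sums to be $e_1,\dots,e_d$, and put
$$\fa=(u_1,\dots,u_d),\qquad\bR=\hR/\fa .$$

The regular ring $\bR$ is the completed local ring of $Z(\hM)^\sigma$ at $1$. Since $\ell$ is good, $\theta$ identifies it with the completion of $k[\Lambda]$ at $t$. The completion of $R_b$ at $y$ is a subring of the latter that contains the image of $\hR$. Hence $\widehat R_{b,y}=\bR$, and $\fa$ is the ideal of \S\ref{ss:intro}.

For a special parahoric $\cJ$, the ring $R_b\otimes_R\hR$ acts on $(i_*\cInd_\cJ^Jk)^\wedge$ by Theorem \ref{thm:zhu}(3). Let $\cB_\cJ\in\mathsf D$ be the summand belonging to $y$. Its endomorphism ring is killed by $\fa$.

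\section{The local Abel--Jacobi map}\label{s:local}

\subsection{Construction and statement}
\subsubsection{}
Fix a minuscule $\mu$ lifting $\kappa(b)$, and put $V=V_\mu$ and $\sN=\sN_\mu$. Let $\cJ_1,\dots,\cJ_\sN$ be stabilizers representing the orbits in $\Stop(X_\mu(b))$. Put
$$\cX=\cT(V)^\wedge=\hR\otimes V,\qquad\cP=\bigoplus_a\cB_{\cJ_a}.$$
Thus $\cP$ is the summand of $(i_*\Pi_\mu)^\wedge$ at $y$. Proposition \ref{prop:split} and the counit $i_*i^!\to\mathrm{id}$ give the \emph{Gysin map} $\gamma:\cP\to\cX[d]$.

Let $\cB=\cB_\cJ$ for any special $\cJ$. Combine adjunction, \eqref{eq:bc}, Proposition \ref{prop:split} and Lemma \ref{lem:hecke}. Since maximal Cohen--Macaulay modules over $\bR$ are free, we obtain for every dominant $\nu$
\begin{equation}\label{eq:key}
\RHom(\cB,\hR\otimes V_\nu)\cong\bR^{\,\sN_\nu}[-d]\oplus K_\nu .
\end{equation}
Here $K_\nu$ is a bounded complex of finite free $\bR$-modules in degrees $>d$. For $\nu=\mu$, composition with $\gamma$ identifies $\Hom(\cB,\cP)$ with the first summand.

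The Koszul complex of $u_1,\dots,u_d$ gives a map $\partial:\bR\otimes V\to\cX[d]$. The complex \eqref{eq:key} lies in degrees $\geq d$, and its $H^d$ is killed by $\fa$. So $\partial$ induces a bijection
$$\Hom(\cB,\bR\otimes V)\xrightarrow{\ \sim\ }\Hom(\cB,\cX[d]).$$
Applying this to each $\cB_{\cJ_a}$, we get a unique map
$$\alpha:\cP\longrightarrow\bR\otimes V\qquad\text{with}\qquad\partial\circ\alpha=\gamma .$$
We call it the \emph{local Abel--Jacobi map}. Composition with $\alpha$ is a bijection
\begin{equation}\label{eq:univ}
\Hom(\cB,\cP)\xrightarrow{\ \sim\ }\Hom(\cB,\bR\otimes V).
\end{equation}
Both sides are free of rank $\sN\geq1$ over $\bR$.

\begin{theorem}\label{thm:local}
There is $\lambda\in X^*(S)$ with $\dim V(\lambda)=\sN$ such that the following hold.
\begin{enumerate}
\item The map $\alpha$ factors through $\bR\otimes V(\lambda)$. There is a map $g:B\otimes V(\lambda)\to\cP$ such that $\alpha\circ g$ is the natural surjection onto $\bR\otimes V(\lambda)$.
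\item If $r=d$, then $g$ induces an isomorphism $(B/\fa B)\otimes V(\lambda)\cong\cP$.
\end{enumerate}
\end{theorem}

\subsection{Counting generators}
Fix a Euclidean norm, invariant under $W$ and $\sigma$, on the real span of the roots of $\hG$. For $\xi\in X^*(\hT)$, let $|\xi|$ be the norm of its projection to that span. For $\chi\in X^*(S)$, let $|\chi|$ be the same quantity for the $\sigma$-average of a lift of $\chi$.

\begin{proposition}\label{prop:cyclic}
The complex $\cB=\cB_\cJ$ lies in degrees $\leq0$, and $H^0(\cB)$ is generated by one homogeneous element. Its degree $\lambda$ satisfies $|\lambda|=|\lambda_b|$ and $\dim V_\nu(\lambda)=\sN_\nu$ for all $\nu$.
\end{proposition}

\begin{proof}
The complex $\bR\otimes^L_{\hR}k$ lies in degrees $[-d,0]$, and its $H^{-d}$ is a line. As $k$ is perfect over $\hR$, we may tensor \eqref{eq:key} with $k$. This gives
\begin{equation}\label{eq:count}
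\Ext^{j}(\cB,k\otimes V_\nu)=0\quad(j<0),\qquad\dim\Hom(\cB,k\otimes V_\nu)=\sN_\nu .
\end{equation}

Every character of $S$ occurs in some $V_\nu$. By the graded Nakayama lemma, the top nonzero cohomology module of $\cB$ maps onto some $k(\chi)$. Hence $\cB$ lies in degrees $\leq0$.

Let $\chi_1,\dots,\chi_m$ be the degrees of a minimal set of generators of $H^0(\cB)$. By \eqref{eq:count},
\begin{equation}\label{eq:mult}
\sum_{j=1}^m\dim V_\nu(\chi_j)=\dim V_\nu(\lambda_b)\qquad\text{for all dominant }\nu .
\end{equation}
In particular each $\chi_j$ lifts $\kappa(b)$.

Choose a coset $C\subset X^*(\hT)$ of the root lattice that lifts $\kappa(b)$. For $\chi$ lifting $\kappa(b)$, the set $C_\chi=\{\xi\in C:\xi|_S=\chi\}$ is a coset of a lattice $L$ independent of $\chi$. This lattice spans the orthogonal complement of the $\sigma$-invariants in the span of the roots.

The sum over a $W$-orbit in $C$ is an integral combination of the characters of the $V_\nu$. So \eqref{eq:mult} holds for each orbit sum. Multiplying by $e^{-\epsilon|\xi|^2}$ and summing over the orbits gives
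$$\sum_{j=1}^m\sum_{\xi\in C_{\chi_j}}e^{-\epsilon|\xi|^2}=\sum_{\xi\in C_{\lambda_b}}e^{-\epsilon|\xi|^2}\qquad(\epsilon>0).$$
By Poisson summation there are $c_1,c_2>0$, depending only on $L$, such that
$$\sum_{\xi\in C_\chi}e^{-\epsilon|\xi|^2}=c_1\,\epsilon^{-(\operatorname{rank}L)/2}\,e^{-\epsilon|\chi|^2}\big(1+O(e^{-c_2/\epsilon})\big)\qquad(\epsilon\to0).$$
Therefore
$$\sum_{j=1}^me^{-\epsilon|\chi_j|^2}=e^{-\epsilon|\lambda_b|^2}+O(e^{-c_2/\epsilon}).$$
The constant terms give $m=1$, and the linear terms give $|\chi_1|=|\lambda_b|$. The last assertion is now \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(1)]
Let $\lambda_a$ be the degree of a generator of $H^0(\cB_{\cJ_a})$. Since $B(\lambda_a)$ is projective, the generator defines a map $g_a:B(\lambda_a)\to\cB_{\cJ_a}$. Let $w_a\in\bR\otimes V(\lambda_a)$ be its image under $\alpha$. Put $\cB=\cB_{\cJ_1}$ and $\lambda=\lambda_1$.

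A map from $\cB$ to $\bR\otimes V$ factors through $H^0(\cB)/(N_1,\dots,N_r)$. This quotient is a cyclic $\bR$-module in degree $\lambda$. By \eqref{eq:univ} it has a nonzero map to a free module over the domain $\bR$, so it is free of rank one. Thus every element of $\bR\otimes V(\lambda)$ is the image of the generator under some map $\cB\to\bR\otimes V$.

By \eqref{eq:univ}, each such map factors through $\alpha$. So the $w_a$ with $\lambda_a=\lambda$ span $\bR\otimes V(\lambda)$, which is free of rank $\sN$. There are only $\sN$ indices $a$. Hence all $\lambda_a$ equal $\lambda$, and the $w_a$ form a basis.

Lift the $w_a$ to a basis of $\hR\otimes V(\lambda)$, and use it to identify $B\otimes V(\lambda)$ with $B(\lambda)^\sN$. Then $g=\bigoplus_ag_a$ has the required property.
\end{proof}

\subsection{Cohen--Macaulayness}
With coefficients of characteristic zero, the Cohen--Macaulay property below is proved in \cite{Zhu25} by a different method.

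\begin{proof}[Proof of Theorem \ref{thm:local}(2)]
Let $Q=\cInd_\cJ^Jk$ and $\cB=\cB_\cJ$. By the duality of \S\ref{sss:isoc},
$$\RHom(\cT(\Delta_\nu),i_*Q)\cong\RHom_J(Q,C_\nu),$$
where the action of $R_b$ is twisted by an involution. By Proposition \ref{prop:split} and Lemma \ref{lem:hecke}, this is a complex of maximal Cohen--Macaulay $R_b$-modules in degrees $\geq d$. So $\RHom(\hR\otimes\Delta_\nu,\cB)$ is a complex of free $\bR$-modules in degrees $\geq d$. Applying $\RHom_{\hR}(k,-)$ gives
$$\Ext^j(k(\chi),\cB)=0\qquad\text{for all $\chi$ and all }j<d+\dim\bR=\dim B .$$

By local duality over the Gorenstein ring $B$, the complex $\cB^\vee=\RHom_B(\cB,B)$ lies in degrees $\leq0$. It lies in degrees $\geq0$ by Proposition \ref{prop:cyclic}. So it is a module, and $\cB=\cB^{\vee\vee}$ lies in degrees $\geq0$. Thus $\cB$ is a maximal Cohen--Macaulay module.

If $r=d$, then $B/\fa B=\bR[N_1,\dots,N_d]$ is a domain of dimension $\dim B$. The module $\cB$ is cyclic over it and has full dimension. Hence $\cB\cong(B/\fa B)(\lambda)$.
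\end{proof}

\subsection{The action of Frobenius}
\subsubsection{}\label{sss:localf}
Let $f$ be even with $\sigma^f=1$, and put $q=p^f$. The operator $(b\sigma)^f$ permutes $\Stop(X_\mu(b))$ and commutes with $J$. Normalizers of parahoric subgroups are compact modulo the center, and there are finitely many orbits. So after replacing $f$ by a multiple, we may assume that $(b\sigma)^f$ acts as $\zeta(p)$ for a central cocharacter $\zeta$ defined over $\Q_p$.

Put $\Phi=q^{d/2}\phi^f\in\End(\cX)$. It acts on $\hR\otimes V(\chi)$ by the scalar
$$\varphi_\chi=q^{d/2}\chi(s^f)\,\chi(x)^f\in\hR^\times .$$
By Theorem \ref{thm:zhu}(1), $\Phi$ is the Frobenius for the Tate twist in which fundamental classes live. So it acts on $\Pi_\mu$ as $\zeta(p)^{\pm1}$. Let $z\in R$ be the central Hecke operator whose transfer acts in the same way. It is the character $\zeta^{\pm1}$ of $\hG$.

\begin{proposition}\label{prop:frob}
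We have $\varphi_\lambda\equiv z\pmod\fa$. If $d=1$, then $\varphi_\lambda=z\,(1+u_1)^{\pm f/2}$.
\end{proposition}

\begin{proof}
On the left side of \eqref{eq:univ}, $\Phi$ acts by $z$. On the right side it acts by $\varphi_\lambda$. Both sides are nonzero free $\bR$-modules, so $\varphi_\lambda\equiv z$.

It follows that $\varphi_\lambda/z=\eta(x)$, where $\eta=f\lambda\mp\zeta$ is a character of $S^\circ$ that is trivial on $(Z(\hM)^\sigma)^\circ$. If $d=1$, then $\eta$ is a rational multiple of $\beta_1$. By Proposition \ref{prop:cyclic},
$$|\eta|=f|\lambda|=f|\lambda_b|=\tfrac f2|\beta_1| .$$
So $\eta=\pm\frac f2\beta_1$.
\end{proof}

\section{Arithmetic level raising}\label{s:global}

\subsection{Shimura varieties}
\subsubsection{}\label{sss:f}
We return to the setting of \S\ref{ss:intro}. Choose $f$ as in \S\ref{sss:localf}. After replacing $f$ by a multiple, we may also assume that $\zeta(p)$ acts trivially on $\Sh_\cI$ and that the components of $Y_\bas$ are defined over $\F_q$. Put $U=Y\setminus Y_\bas$.

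The perfection of $Y$ is the fiber product over $\Isoc_G$ of the Igusa stack and the stack of local shtukas bounded by $\mu$ \cite{DHKZ}. This leads to the following result; see \cite[\S6]{Zhu25}, \cite[Theorem 1.10]{YZ} and \cite{Wu}. We have dualized the statements there by Poincar\'e duality.

\begin{theorem}\label{thm:global}
There is an ind-coherent complex $\mathfrak I$ on $\Loc$, with an action of the prime-to-$p$ Hecke algebra, such that $\VV(-)=\RHom(-,\mathfrak I)^*$ has the following properties.
\begin{enumerate}
\item $\VV\LL$ sends $i_*i^!\cT(V)\to\cT(V)$ to
$$R\Gamma_{Y_\bas}(Y,k(\tfrac n2))[n]\longrightarrow R\Gamma(Y,k(\tfrac n2))[n],$$
compatibly with Frobenius and the prime-to-$p$ Hecke operators. The ring $R$ acts on the cohomology of $Y$ by the Hecke operators at $p$.
\item For a projective representation $P$ of $J$, the complex $\VV\LL(i_*P)$ lies in degree $0$.
\item $\VV(\Spr\otimes V)\cong R\Gamma(\Sh_\cI,k(\frac n2))[n]$. This is equivariant for the prime-to-$p$ Hecke algebra, for the Iwahori--Hecke algebra $\End(\Spr)$, and for the Weil group of $E_v$ acting tautologically on $V$.
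\end{enumerate}
\end{theorem}

\subsubsection{}
Pull $\mathfrak I$ back to $[\Spec B/S]$, take $\Ext^{-j}(-,\mathfrak I)$, localize at $\fn$ and dualize. This gives a covariant $\hR$-linear cohomological functor $(F^j)_j$ on $\mathsf D$. On the objects in Theorem \ref{thm:global} it computes the localization at $\fm$, because their cohomology is finite-dimensional. We trivialize Tate twists, and let $\Frob_q$ act on $k(c)$-coefficients through $\Phi$.

Proposition \ref{prop:split} and Theorem \ref{thm:global}(1),(2) give $F^0(\cP)=\cZ_{\fn,y}$. Assume (H1) from now on. By Lemma \ref{lem:model} and Theorem \ref{thm:global}(3),
\begin{equation}\label{eq:van}
F^j(B_A(\chi))=0\qquad\text{for $j\neq0$, all $A$, and all weights $\chi$ of }V .
\end{equation}
In particular $F^j(\cX)=0$ for $j\neq0$, and
$$H=F^0(\cX)=\bigoplus_\chi H_\chi,\qquad H_\chi=F^0(\hR\otimes V(\chi)).$$
Dividing successively by $u_1,\dots,u_d$ gives $F^0(\bR\otimes V)=H/\fa H$. The higher Abel--Jacobi map is
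$$\AJ=F^0(\alpha):\cZ_{\fn,y}\longrightarrow H/\fa H .$$

\begin{definition}\label{def:general}
A regular parameter $s$ is \emph{general} if it satisfies the following conditions.
\begin{enumerate}
\item[(G1)] For each $i\leq r$, the subspace $e_iV$ contains a nonzero eigenspace of $s^f$.
\item[(G2)] At most one weight $\chi$ of $S$ on $V$ has $\chi(s^f)=q^{-d/2}$.
\end{enumerate}
\end{definition}

\subsection{Ihara's lemma}
Put $\mathsf H_A=F^0(B_A\otimes V)$, with weight summands $\mathsf H_{A,\chi}$. Thus $\mathsf H_{\{1,\dots,r\}}=H$.

\begin{proposition}\label{prop:ihara}
Let $s$ be regular, and assume \textup{(H1)}, \textup{(H2)} and \textup{(G1)}. Then $\mathsf H_\emptyset\to H$ is surjective. If $H^n(\Sh_\cI,k)/\fm$ is unramified at $v$, this map is bijective modulo $\fm$.
\end{proposition}

\begin{proof}
It suffices to treat $\pi:\mathsf H_A\to\mathsf H_{A'}$, where $i\notin A$ and $A'=A\cup\{i\}$.

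By Lemma \ref{lem:model}, the projectors onto $B_A$ and $B_{A'}$ and the surjection between them lie in $\End(\Spr)\otimes_R\hR$. By Theorem \ref{thm:global}(3), they act on $H^n(\Sh_\cI,k)_\fm$ through Hecke operators. So $\mathsf H_A$ and $\mathsf H_{A'}$ are Galois-stable summands, and $\pi$ is Galois-equivariant. The operator $q^{n/2}\Frob_q$ has the single eigenvalue $\chi(s^f)$ on $\mathsf H_{A,\chi}$.

By (G1), choose an eigenvalue $\xi$ of $s^f$ whose eigenspace lies in $e_iV$. Let $\chi$ be any weight of $V$ with $\chi(s^f)=\xi$. Then $e_i:V(\chi+\beta_i)\to V(\chi)$ is surjective. In particular $\chi+\beta_i$ is a weight of $V$.

Put $L=(B_A/u_i)(\chi+\beta_i)$. By \eqref{eq:ses1} and \eqref{eq:van}, we have $F^1(L)=0$, and $F^0(B_A(\chi+\beta_i))$ surjects onto $F^0(L)$. So \eqref{eq:ses2} gives an exact sequence
\begin{equation}\label{eq:four}
F^0(B_A(\chi+\beta_i))\xrightarrow{\ N_i\ }F^0(B_A(\chi))\longrightarrow F^0(B_{A'}(\chi))\longrightarrow0 .
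\end{equation}
Hence $\xi$ is not an eigenvalue on the Galois module $\operatorname{coker}\pi$. By (H2), this cokernel is zero.

For the second claim, note that a generator of tame inertia acts on $B_A\otimes V$ by $\exp(\sum_jN_je_j)$. The $\beta_j$ are independent, so its component from weight $\chi+\beta_i$ to weight $\chi$ is $N_i\otimes e_i$. The weight decomposition commutes with $\fm$, and inertia acts trivially modulo $\fm$. Therefore the image of $N_i\otimes e_i$ lies in $\fm\mathsf H_{A,\chi}$.

By \eqref{eq:four} and the surjectivity of $e_i$, this image is the kernel of $\pi$ in weight $\chi$. So $\xi$ is not an eigenvalue on the kernel of $\mathsf H_A/\fm\to\mathsf H_{A'}/\fm$. By (H2), that kernel is zero.
\end{proof}

\subsection{Proof of Theorem A}
We prove a version in which (G2) is needed only to describe the image.

\begin{theorem}\label{thm:main}
Let $s$ be a regular level raising parameter, and let $\lambda$ be as in Theorem \ref{thm:local}. Assume \textup{(H1)}, \textup{(H2)} and \textup{(G1)}.
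\begin{enumerate}
\item The image of $\AJ$ is $H_\lambda/\fa H_\lambda$.
\item If $r=d$ and $H^n(\Sh_\cI,k)/\fm$ is unramified at $v$, then $\AJ$ induces an isomorphism $\cZ_{\fn,y}/\fm\cong H_\lambda/\fm$.
\item We have $H_\lambda\subset H^\Tate$, with equality under \textup{(G2)}.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Theorem \ref{thm:local}(1), $\AJ$ takes values in $H_\lambda/\fa H_\lambda$. Moreover the composite
\begin{equation}\label{eq:comp}
\mathsf H_{\emptyset,\lambda}\xrightarrow{\ F^0(g)\ }\cZ_{\fn,y}\xrightarrow{\ \AJ\ }H_\lambda/\fa H_\lambda
\end{equation}
is the natural map. It is surjective by Proposition \ref{prop:ihara}.

(2) For disjoint subsets $A,A'\subset\{1,\dots,d\}$, put $B_{A,A'}=B_A/(u_j:j\in A')$. Induction on $|A'|$, using \eqref{eq:van} and \eqref{eq:ses1}, shows that $F^j(B_{A,A'}(\lambda))=0$ for $j>0$. By \eqref{eq:ses1} again, each map
$$F^0(B_{\emptyset,A'}(\lambda))\longrightarrow F^0(B_{\emptyset,A'\cup\{i\}}(\lambda))$$
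is surjective. By Theorem \ref{thm:local}(2), $F^0(g)$ is therefore surjective. The composite \eqref{eq:comp} is bijective modulo $\fm$ by Proposition \ref{prop:ihara}. Hence so is $\AJ$.

(3) We may assume $H\neq0$. The operator $z$ acts trivially on $H$ by the choice of $f$, so $z(s)=1$. Proposition \ref{prop:frob} gives $\lambda(s^f)=q^{-d/2}$. The claim follows, because $\Frob_q$ has the single eigenvalue $q^{d/2}\chi(s^f)$ on $H_\chi$.
\end{proof}

\subsection{Proof of Theorem B}\label{ss:proofB}
Let $d=1$, and write $u=u_1$. We may assume $H\neq0$.

The cohomology of $Y$ is a summand of that of $\Sh_\cI$. So by (H1), the localized integral cohomology of $Y$ is free and lies in degree $n=2c-1$. We get an exact sequence of free $\cO$-modules
$$0\to H^n(Y,\cO(c))_\fn\to H^n(U,\cO(c))_\fn\to\cZ_{\cO,\fn}\to0 .$$
The Abel--Jacobi map lifts a cycle to the middle term, applies $\Frob_q-1$, and passes to the Frobenius coinvariants of the first term. By Nakayama's lemma it suffices to prove
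$$H\subset(\Frob_q-1)\,H^n(U,k(c))_\fn .$$
By Theorem \ref{thm:main}(3), $\Frob_q-1$ is invertible on $H_\chi$ for $\chi\neq\lambda$. It remains to treat $H_\lambda$.

Complete $(i_*i^!\cT(V))^\wedge\to\cX$ to a triangle with second map $j:\cX\to\cX^\circ$. Then $F^0(\cX^\circ)$ is a summand of $H^n(U,k(c))_\fn$, and $F^0(j)$ is restriction to $U$.

By adjunction and \eqref{eq:bc}, there are no nonzero maps from $\cP$ or from $(i_*i^!\cT(V))^\wedge$ to shifts of $\cX^\circ$. So each endomorphism of $\cX$ extends uniquely to $\cX^\circ$. This applies to $\Phi$ and to the projector $\varepsilon$ onto weight $\lambda$. The relation $\Phi\varepsilon=\varphi_\lambda\varepsilon$ therefore holds on $\cX^\circ$.

Let $\mathrm{pr}:B\otimes V(\lambda)\to\cX$ be the natural map. By Theorem \ref{thm:local}(1), the composite
$$B\otimes V(\lambda)\xrightarrow{\ j\circ\mathrm{pr}\ }\cX^\circ\longrightarrow\cX^\circ\otimes^L_{\hR}\bR$$
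factors through $\cP$, so it is zero. Hence $j\circ\mathrm{pr}=u\psi$ for some $\psi:B\otimes V(\lambda)\to\cX^\circ$. Replacing $\psi$ by $\varepsilon\psi$, we may assume $\Phi\psi=\varphi_\lambda\psi$.

Since $\ell\nmid f$, Proposition \ref{prop:frob} gives $\varphi_\lambda/z-1=wu$ with $w\in\hR^\times$. The operator $z$ acts trivially on $\mathsf H_{\emptyset,\lambda}\subset H^n(\Sh_\cI,k)_\fm$. So for $h\in\mathsf H_{\emptyset,\lambda}$ we have
$$(\Frob_q-1)\,\psi(w^{-1}h)=\psi\big((\varphi_\lambda-1)w^{-1}h\big)=u\psi(h)=j(\mathrm{pr}(h)).$$
By Proposition \ref{prop:ihara}, every element of $H_\lambda$ has the form $\mathrm{pr}(h)$. This proves Theorem B. \qed

\subsection{Examples}\label{ss:examples}
We illustrate Definition \ref{def:general}. Assume that the order of $p$ modulo $\ell$, and hence $\ell$ itself, is large in terms of $f$ and the root datum.

\subsubsection{}
Let $d=1$, and take $t$ in general position in $(Z(\hM)^\sigma)^\circ$. This torus and $2\rho_M$ generate $S^\circ$. So $s$ is regular with $r=1$, and $s^f$ separates the weights of $S$ on $V$. This gives (G2). The vector $e_1$ belongs to an $\mathfrak{sl}_2$-triple that acts nontrivially on $V$. Every weight space on which $2\rho_M$ is positive lies in $e_1V$, which gives (G1).

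For instance, take a unitary group of signature $(a,a')$ at one real place and definite at the others, with $a$ and $a'$ odd. Let $p$ split in the totally real field, and let the relevant prime above $p$ be inert in the CM field. Then $d=1$ and
$$\sN=\binom{(a+a')/2-1}{(a-1)/2}.$$
The case $a=1$ is the setting of \cite{LTX}.

\subsubsection{}
Suppose that $\mu$ is nontrivial on exactly one factor of $G_{\mathrm{ad}}$, and that this factor is $\mathrm{PGSp}_{2g}$. This happens for compact quaternionic forms of Siegel varieties at split primes. Then $V$ is the spin representation, $d=\lceil g/2\rceil$, $\sN=1$, and $\dim Y_\bas=\lfloor g^2/4\rfloor$.

Up to a scalar, $s$ acts on $V$ by
$$\bigotimes_{j=1}^{\lfloor g/2\rfloor}\mathrm{diag}(t_j,\,p^{1/2},\,p^{-1/2},\,t_j^{-1}),$$
with one more factor $\mathrm{diag}(p^{1/2},p^{-1/2})$ if $g$ is odd. The scalar has trivial $f$-th power when $z(s)=1$.

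For $t_j$ in general position, $s$ is regular with $r=d$. The eigenvalues $q^{d/2}$ and $q^{-d/2}$ of $s^f$ are simple, and the eigenline of the first lies in every $e_iV$. So $s$ is general, and it satisfies the local condition in Theorem A(2).

\subsubsection{}
If $M$ has a factor $\mathrm{GL}_5$ on which $b$ has slope $2/5$, conditions (G1) and (G2) can fail for all $t$. Theorem \ref{thm:local} still applies. By \eqref{eq:comp}, it reduces the surjectivity of $\AJ$ onto $H_\lambda/\fa H_\lambda$ to that of $\mathsf H_{\emptyset,\lambda}\to H_\lambda$. We do not prove the latter in this case.

\end{document}
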